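\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\frakg}{{\mathfrak g}}
\newcommand{\frakh}{{\mathfrak h}}
\newcommand{\frakt}{{\mathfrak t}}
\newcommand{\frakG}{{\mathfrak G}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\la}{\lambda}
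\newcommand{\La}{\Lambda}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ad}{\on{ad}}
\newcommand{\Bun}{{\on{Bun}}}
\newcommand{\End}{\on{End}}
\newcommand{\Gr}{{\on{Gr}}}
\newcommand{\GR}{{\on{GR}}}
\newcommand{\Kl}{{\on{Kl}}}
\newcommand{\Lie}{\on{Lie}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\tbox}{\mathbin{\widetilde\boxtimes}}
\newcommand{\pp}[1]{(\!(#1)\!)}

\title[Metaplectic Kloosterman connections]{The metaplectic Kloosterman connection is a Frenkel--Gross connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We extend to all metaplectic covers the theorem of Zhu (\cite{Zhu}) which identifies the Kloosterman connection of Heinloth--Ng\^o--Yun (\cite{HNY}) with the connection of Frenkel--Gross (\cite{FG}). Let $G$ be simple and simply connected. Twist the D-modules on the moduli stack of \cite{HNY} by any rational power $\kappa$ of the basic line bundle, and by any exponent $a$ at $0$. The Hecke operators are then indexed by the representations of the metaplectic dual group $H$ of Finkelberg--Lysenko (\cite{FL}). We prove that the twisted automorphic D-module is a Hecke eigensheaf, and that its eigenvalue is the $H$-connection
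\[d+(a+f+c\,t\,e_0)\frac{dt}{t},\]
with an explicit constant $c$. The precise statement, which involves a choice of sign in type $D_{2n}$, is Theorem \ref{main}. For irrational $\kappa$ there are no non-trivial Hecke operators, so the theorem covers every level at which the question arises.

Zhu's theorem is the case $\kappa=0$, $a=0$. Lam--Templier (\cite{LT}) allowed arbitrary $a$, Xu--Zhu (\cite{XZ}) matched the parameters canonically, and Chen--Yi (\cite{CY}) treated a family of Yun's epipelagic data (\cite{Yun}). These results concern integral $\kappa$, and they rest on the center of the affine algebra at the critical level. That center is not available when $\kappa\notin\bbZ$, and we know of no earlier treatment of this case.

We therefore work directly with the Hecke operators. For each representation $V$ of $H$ they produce a connection $\Kl(V)$, which is a Fourier transform, as in \cite{Yun}. We find its exponential factors at $\infty$ by stationary phase: the critical points are the modifications that preserve a certain Higgs field. We find its exponents at $0$ from nearby cycles, as in \cite{HNY}, combined with torus localization. It is not clear beforehand that $\Kl$ respects the commutativity constraints. We prove this for generic $a$ and then deform. A rigidity lemma shows that the local data determine the resulting $H$-connection.

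\section{Recollection of \cite{FL} and \cite{FG}}\label{recon}

All D-modules are holonomic. Regular ones are identified with perverse sheaves, and shifts in smooth pull-backs are omitted. We write $e^F$ for $(\calO,d+dF)$. For a linear form $b$ on the Lie algebra of a torus, $y^b$ denotes $(\calO,d+\langle b,dy/y\rangle)$. Let $X=\bbG_m\subset\bbP^1$, with coordinate $t$. The \emph{exponents} of a regular singular connection at $0$ are the eigenvalues of its residue, taken in $\bbC/\bbZ$.

Let $G$ be a simple, simply connected complex group of rank $\ell$, with opposite Borel subgroups $B=TU$ and $B^-=TU^-$, Weyl group $W$ and Coxeter number $h$. On $\La=X_*(T)$ take the invariant form for which short coroots have square length $2$. Fix $\kappa\in\bbQ$, with denominator $N$. Put
\[\La_N=\{\mu\in\La\mid(\mu,\La)\subset N\bbZ\},\]
and let $n_i$ be the denominator of $(\alpha_i^\vee,\alpha_i^\vee)/2N$. The \emph{metaplectic dual group} $H$ is the almost simple group whose maximal torus $T_H$ has character lattice $\La_N$, with simple roots $n_i\alpha_i^\vee$ and simple coroots $\alpha_i/n_i$. Thus $\frakt_H=\frakt^*$, and $H$ has Weyl group $W$ and Coxeter number $h$. Its center is cyclic, unless $G=\on{Spin}_{4n}$ and $N$ is even.

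Let $\Gr=G\pp z/G[[z]]$, let $\calL$ be the ample generator of its Picard group, and let $\widetilde\Gr$ be the associated $\bbG_m$-torsor. Let $\on{Sat}_\kappa$ be the convolution category of $G[[z]]$-equivariant D-modules on $\widetilde\Gr$ that are $(\bbG_m,y^\kappa)$-equivariant.

\begin{thm}[\cite{FL}; see also \cite{GL} for the signs]\label{Satake}
There is a monoidal equivalence $\Rep(H)\simeq\on{Sat}_\kappa$, $V\mapsto S_V$, with the following properties.
\begin{enumerate}
\item If $V_\la$ is irreducible of highest weight $\la$, then $S_{V_\la}$ is the intermediate extension of a rank one local system on the preimage of the orbit $\Gr^\la$.
\item The stalk of $S_V$ above $z^\mu$ has Euler characteristic $\dim V(\mu)$.
\item On each pair of irreducible objects, the commutativity constraint of $\Rep(H)$ agrees up to sign with the one given by fusion.
\end{enumerate}
\end{thm}

In \cite{FL} the weight space $V(\mu)$ is the compactly supported cohomology of $S_V$ on the $U\pp z$-orbit of $z^\mu$. This cohomology lies in the even degree $\langle2\rho,\mu\rangle$, and vanishes for $\mu\notin\La_N$. Property (2) follows, because $z^\mu$ is the only $T$-fixed point of the orbit.

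We recall the Hecke operators. Let $\calG$ be an integral model of $G$ over $\bbP^1$ which is constant over $X$, and such that $\calG(\calO_0)$ is the Iwahori subgroup $I^-$ attached to $B^-$. Put $\bT=\bbG_m\times T$. The basic line bundle on $\Bun_G$, also denoted by $\calL$, and the $B^-$-reduction at $0$ define a $\bT$-torsor over $\Bun_\calG$. Groups act on frames on the right. Fix $a\in\frakt^*$ and put $\chi=(\kappa,a)$. A \emph{$\chi$-twisted D-module} on $\Bun_\calG$ is a $(\bT,y^\chi)$-equivariant D-module on this torsor.

The Hecke stack classifies a point $x\in X$ and two $\calG$-torsors $\calF,\calF'$ identified away from $x$. We always use the local coordinate $z=t-x$. A frame of $\calF$ near $x$ turns $\calF'$ into a point of $\Gr$, at which the fiber of $\calL$ is $\calL_{\calF'}\otimes\calL_\calF^{-1}$. So for a twisted D-module $M$ in the variable $\calF$ we can form $M\tbox S_V$, which is twisted in the variable $\calF'$. Locally in the smooth topology it is an external product. We denote by $M*S_V$ its direct image under the ind-proper map $(\calF',x)$ to $\Bun_\calG\times X$.

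By fusion, $(M*S_V)*S_{V'}$ and $(M*S_{V'})*S_V$ are isomorphic over the whole of $X^2$, once the two points are interchanged. Off the diagonal, this isomorphism exchanges the order of the two modifications. On the diagonal, it is the map $M*S_{V\otimes V'}\simeq M*S_{V'\otimes V}$ given by the fusion constraint.

\medskip

We turn to connections. Let $f=f_1+\dots+f_\ell\in\frakh=\Lie H$ be a sum of non-zero root vectors for the negative simple roots, and let $e_0$ be a highest root vector. For $a\in\frakt_H$ and $c\in\bbC^\times$ put
\[\nabla_{a,c}=d+(a+\phi_c)\frac{dt}{t},\qquad \phi_c=f+c\,t\,e_0 .\]
The connection of \cite{FG} is the case $a=0$. We write $\nabla_{a,c}(V)$ for the connection attached to $V\in\Rep(H)$.

Let $\zeta=e^{2\pi i/h}$, and let $\check\rho$ be the half sum of the positive coroots of the group under discussion. We use the following results of Kostant (\cite{Ko}), for $G$ as well as for $H$. The element $Y_c=f+ce_0$ is regular semisimple. The basic invariants of degree less than $h$ vanish on it, and the one of degree $h$ is a fixed non-zero multiple of $c$. The automorphism $\Ad(\zeta^{-\check\rho})$ multiplies $Y_c$ by $\zeta$, and acts on its centralizer in $\frakh$ without non-zero fixed vectors.

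Let $\eta_c\in\frakt_H$ be conjugate to $Y_c$. The substitution $t=u^h$, followed by the gauge transformation $u^{-\check\rho}$ of the adjoint group, turns $\nabla_{a,c}$ into
\begin{equation}\label{uform}
d+\Bigl(hY_c+\frac{ha+\check\rho}{u}\Bigr)du .
\end{equation}
So $\nabla_{a,c}(V)$ has exponential factors $e^{h\langle\eta_c,\mu\rangle u}$ at $\infty$, where $\mu$ runs over the weights of $V$. Its exponents at $0$ are the $\langle a,\mu\rangle$.

The next lemma is a variant of the rigidity theorems of Kamgarpour--Sage, Yi and Hohl--Jakob (\cite{KS,Yi,HJ}). We give a proof, since we need every isogeny type and every monodromy.

\begin{lem}\label{rigid}
\textup{(1)} The isomorphism class of $\nabla_{a,c}$ depends only on $c$ and on the $W$-orbit of $\exp(2\pi ia)\in T_H$.

\textup{(2)} An $H$-connection on $X$ which is regular singular at $0$ and has slope $1/h$ at $\infty$ is isomorphic to some $\nabla_{a,c}$.
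\end{lem}

\begin{proof}
Let $J_0\subset H\pp t$ and $J_\infty\subset H\pp{t^{-1}}$ be the Iwahori subgroups attached to the negative and the positive Borel subgroup. Put $f_0=cte_0$, so that $f_0,\dots,f_\ell$ are simple root vectors for $J_0$. An element of length zero in the extended affine Weyl group of $H$, or of $H_{\ad}$, permutes their lines. It has a representative over $\bbC[t^{\pm1}]$ which fixes $\phi_c$: adjust by the torus so as to recover $f$, and note that $c$ is determined by the invariant polynomials. This representative normalizes $J_0$ and $J_\infty$, and changes $d$ by an element of $\frakt_H\,dt/t$.

(1) Let $x_i$ be the affine root vector opposite to $f_i$, normalized so that $[x_i,f_i]$ is the coroot. Define $\beta_i(a)$ by $[t\partial_t+a,x_i]=\beta_i(a)x_i$. Since $[x_i,f_j]=0$ for $j\ne i$, conjugation by $\exp(-\beta_i(a)x_i)$ takes $t\partial_t+a+\phi_c$ to
\[t\partial_t+a-\beta_i(a)[x_i,f_i]+\phi_c .\]
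So the simple affine reflections of $a$ are realized by gauge transformations. Together with the elements of length zero they generate $W\ltimes X_*(T_H)$.

(2) By \cite{FZ}, every $H_{\ad}$-connection on a punctured disc admits an oper structure. So at $\infty$ our connection is $H_{\ad}\pp{t^{-1}}$-equivalent to $d+(f+\sum v_i(t)p_i)\,dt/t$. Here the $p_i$ are homogeneous vectors spanning Kostant's slice, of principal degrees $d_1\le\dots<d_\ell=h-1$, and $p_\ell=e_0$. Let $r=\max_i\deg(v_i)/(d_i+1)$. The slope is $\max(0,r)$, since for $r>0$ conjugation by $t^{-r\check\rho}$ produces a non-nilpotent leading term. Hence $\deg v_\ell=1$, and $\deg v_i\le0$ for $i<\ell$. In other words, the coefficient of $dt/t$ lies in $\phi_c+\Lie J_\infty$ for some $c\neq0$. The elements of length zero represent all cosets of the image of $H\pp{t^{-1}}$ in $H_{\ad}\pp{t^{-1}}$, so the same form is attained in an $H$-frame.

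At $0$ there is a frame with a logarithmic pole. After conjugating the residue, the coefficient of $dt/t$ lies in $\Lie J_0$.

By the Birkhoff decomposition, there are now a frame over $X$ and an element $w$ of the extended affine Weyl group such that the connection is $d+A\,dt/t$, with
\[A\in\frakh[t^{\pm1}]\cap(\phi_c+\Lie J_\infty)\cap\Ad(w)\Lie J_0 .\]
The algebra $\Ad(w)\Lie J_0$ contains every affine root component of $A$, and in particular $f_0,\dots,f_\ell$. So it equals $\Lie J_0$. Thus $A-\phi_c$ lies in $\Lie J_0\cap\Lie J_\infty=\frakt_H$.
\end{proof}

Call $a$ \emph{generic} if $\langle a,\mu\rangle\notin\bbQ$ for all non-zero $\mu\in\La_N$.

\begin{lem}\label{schur}
If $a$ is generic and $V$ is irreducible, then $\End\nabla_{a,c}(V)=\bbC$.
\end{lem}

\begin{proof}
Put $a_1=ha+\check\rho$. By \eqref{uform}, a non-zero endomorphism gives a Laurent polynomial $\sum_{k=m}^ng_ku^k$, with $g_k\in\End V$ and $g_m,g_n\ne0$, such that
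\[(k+\ad a_1)g_k+h[Y_c,g_{k-1}]=0\quad\text{for all }k.\]
For $k=m$, genericity gives $m=0$. For $k=n+1$ we get $[Y_c,g_n]=0$.

The element $a_1$ is fixed by $\Ad(\zeta^{-\check\rho})$. So it is orthogonal to the centralizer of $Y_c$, and $a_1=[Y_c,a_2]$ for some $a_2$. Then $[a_1,g_n]=[Y_c,[a_2,g_n]]$, and the equation for $k=n$ puts $ng_n$ in the image of $\ad Y_c$. Since $\ad Y_c$ is semisimple, $n=0$.

Thus the endomorphism is a constant which commutes with $a_1$ and $Y_c$. These two elements generate $\frakh$, because $\ad a_1$ has distinct eigenvalues on $f_1,\dots,f_\ell,e_0$. Schur's lemma concludes the proof.
\end{proof}

\section{The comparison}

Let $I(1)\subset G[[t^{-1}]]$ be the preimage of $U$. Fix a character $\Psi:I(1)\to\bbG_a$ which is non-trivial on each of the $\ell+1$ simple affine root groups. As in \cite{Zhu}, let $\calG(0,1)$ and $\calG(0,\Psi)$ be the models with level $I^-$ at $0$, and with level $I(1)$, respectively $\ker\Psi$, at $\infty$. Then $\Bun:=\Bun_{\calG(0,\Psi)}$ is a $\bbG_a$-torsor over $\Bun_{\calG(0,1)}$. We use two facts from \cite[\S1 and Lemma 2.3]{HNY}.
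\begin{itemize}
\item[(A)] The trivial bundle is an open point of $\Bun_{\calG(0,1)}$ without automorphisms. Its preimage is an open substack $j:\bbA^1\to\Bun$, whose origin is the trivial bundle $\star$.
\item[(B)] The automorphism group of any other point of $\Bun_{\calG(0,1)}$ has a subgroup which maps isomorphically onto $I(1)/\ker\Psi=\bbG_a$.
\end{itemize}
We trivialize the $\bT$-torsor over $\bbA^1$ by means of the $\bbG_a$-action, and write $s$ for the coordinate on $\bbA^1$.

The subgroups in (B) have no characters, so they act trivially on the fibers of the $\bT$-torsor. Hence, for every $\chi$, a twisted $(\bbG_a,e^s)$-equivariant complex has zero stalks and costalks outside $\bbA^1$. The automorphic D-module is
\[\calA=\calA_\chi:=j_!e^s=j_*e^s ,\]
and for any variety $Z$ the functor $M\mapsto\calA\boxtimes M$ identifies complexes on $Z$ with twisted equivariant complexes on $\Bun\times Z$. Hecke operators preserve equivariance. So the formula
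\[\calA*S_V=\calA\boxtimes\Kl(V)\]
defines a monoidal functor $\Kl=\Kl_{\kappa,a,\Psi}$ from $\Rep(H)$ to complexes on $X$. For $\kappa=0$ it is the functor of \cite{HNY}.

We next define the constant $c$. Identify $\frakg^*$ with $\frakg$ by an invariant form, and let $\theta$ be the highest root of $G$. There is a unique $\varphi\in\bigoplus_i\frakg_{-\alpha_i}\oplus t\frakg_\theta\subset\frakg^*[t]$ such that
\[d\Psi(\xi)=\on{Res}_{t=\infty}\langle\varphi,\xi\rangle\frac{dt}{t}\qquad(\xi\in\Lie I(1)).\]
Let $\eta\in\frakt^*=\frakt_H$ be conjugate to $Y:=\varphi(1)\in\frakg^*$. Since $G$ and $H$ have the same Weyl group, Kostant's results show that there is a unique $c(\Psi)\in\bbC^\times$ for which $f+c(\Psi)e_0$ is conjugate to $\eta$ in $\frakh$.

\begin{thm}\label{main}
For all $\kappa\in\bbQ$, all $a\in\frakt^*$ and all $\Psi$ as above, $\Kl_{\kappa,a,\Psi}$ is a symmetric monoidal functor to connections on $X$, and
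\[\Kl_{\kappa,a,\Psi}\simeq\nabla_{a,c(\Psi)}\]
as $H$-connections. Thus $\calA$ is a Hecke eigensheaf with eigenvalue $\nabla_{a,c(\Psi)}$.

If $G=\on{Spin}_{4n}$ and $N$ is even, this holds after the tensor structure in Theorem \ref{Satake} has been multiplied, if necessary, by a $\pm1$-valued bicharacter of $X^*(Z(H))$. This does not change the connections $\Kl(V)$.
\end{thm}

We begin with a formula for $\Kl(V)$. For $x\in X$ consider the group
\[\frakG_x=\{g:\bbP^1\setminus\{x\}\to G\mid g(0)\in B^-,\ g(\infty)\in U\}.\]
It carries the character $\Psi$, and the homomorphism $\tau$ that sends $g$ to the image of $g(0)$ in $T$. Expansion at $x$ identifies $\frakG_x$ with the open part of $\Gr$ on which the modification of $\star$ is trivial as a $\calG(0,1)$-torsor. Indeed, $g$ is a global frame of that modification, which is therefore the translate of $\star$ by $(\tau(g)^{-1},-\Psi(g))\in T\times\bbG_a$. The frame also trivializes $\calL$ on $\frakG_x$. Let $S^\circ_V$ be the restriction of $S_V$ along this trivialization, tensored with $\tau^*y^a$. From $\calA=j_!e^s$ we obtain, in families over $x$,
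\begin{equation}\label{integral}
\Kl(V)_x=R\Gamma_c(\frakG_x,S_V^\circ\otimes e^\Psi).
\end{equation}

\begin{lem}\label{infty}
Let $V=V_\la$ be irreducible. Then $\Kl(V)$ is a connection on $X$, regular singular at $0$. After the substitution $x=v^h$, its exponential factors at $\infty$ are the $e^{hsv}$ with $s$ in a finite set $\Sigma_\la\subset\bbC$. This set contains $\langle\eta,W\la\rangle$ and lies in the convex hull of $\langle\eta,W\la\rangle$.
\end{lem}

\begin{proof}
We may assume that $\la\neq0$.

\emph{Step 1: reduction to vanishing cycles.} The map $g(t)\mapsto\Ad(v^{\check\rho})g(t/v^h)$ is an isomorphism $\frakG_1\to\frakG_{v^h}$. It multiplies $\Psi$ by $v$, and preserves $\tau$ and the trivialization of $\calL$. In the coordinate $z$ it comes from an action of $\bbG_m$ on $\widetilde\Gr$ which preserves the preimage of $\Gr^\la$. By Theorem \ref{Satake}(1), the pull-back of $S_V$ under this action is $v^b\boxtimes S_V$ for some $b$.

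Let $K=\Psi_!S_V^\circ$, taken at $x=1$. This is a regular complex on $\bbA^1$. By \eqref{integral}, the pull-back of $\Kl(V)$ to the $v$-line is $v^b$ times the Fourier transform of $K$, with kernel $e^{sv}$. The Fourier transform of a regular module is smooth on $\bbG_m$ and regular at $0$. At $\infty$ it is formally a sum of terms $e^{sv}\otimes(\text{regular})$, whose ranks are the dimensions of the vanishing cycles at the points $s$ (\cite{Ma}). So it suffices to show that the vanishing cycles of $K$ lie in degree $0$, and that their support is $h\Sigma_\la$ with $\Sigma_\la$ as stated.

\emph{Step 2: the boundary does not contribute.} This step is in the spirit of the singular support estimates of \cite{NY}. Let $\delta$ be the extension by zero to $\Bun$ of the delta module at $\star\in\bbA^1$. Consider the part of the Hecke stack where $x=1$ and $\calF'\in\bbA^1$, and let $p$ be its projection to $\bbA^1$. The restriction $\calN$ of $\delta\tbox S_V$ to this part is the extension by zero of $S_V^\circ$ from the locus $\calF=\star$. That locus is $\frakG_1$, and $p=-\Psi$ on it. Since $p$ is ind-proper, the vanishing cycles of $K$ are computed by those of $\calN$ along $p$.

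The latter are zero wherever $\calF\notin\bbA^1$. To see this, take a smooth chart $Z\to\Bun$ that includes a frame at $x$ of sufficiently high order. On $Z\times\Gr$, the complex $\calN$ is locally $\delta|_Z\boxtimes S_V$, up to a local system of rank one. Let $z_0\in Z$ lie outside the preimage of $\bbA^1$. The group $\bbG_a$ of (B) acts on $\{z_0\}\times\Gr$, preserves each $G[[z]]$-orbit, and acts on the values of $p$ by non-trivial translations. So $p$ has no critical point on any $\{z_0\}\times\Gr^\nu$. It is then a submersion, at these points, on the strata of a product Whitney stratification adapted to $\calN$. This proves the claim.

The vanishing cycles of $\calN$ are therefore supported at the points of $\frakG_1$ that are critical for the restriction of $\Psi$ to their $G[[z]]$-orbit.

\emph{Step 3: the critical points.} Let $g\in\frakG_1$ and $\xi\in\frakg[[z]]$. The tangent vector $\xi g$ of $\Gr$ equals $g\xi'$, where $\xi'\in\Lie\frakG_1$ is congruent to $\Ad(g^{-1})\xi$ modulo $\frakg[[z]]$. The form $\langle\varphi,\xi'\rangle dt/t$ has no residue at $0$, because $\varphi(0)\in\Lie U^-$ and $\xi'(0)\in\Lie B^-$. By the residue theorem, the derivative of $\Psi$ along $\xi g$ is
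\[d\Psi(\xi')=-\on{Res}_{t=1}\langle\Ad(g)\varphi,\xi\rangle\frac{dt}{t}.\]
So $g$ is critical if and only if $\Ad(g)\varphi$ is regular at $1$. In that case $\Ad(g)\varphi-\varphi$ is regular on $\bbP^1$, with value in $\Lie U^-$ at $0$ and in $\Lie B$ at $\infty$, and hence is zero. Thus the critical points are exactly the $g$ that centralize $\varphi$.

Put $\tilde g(u)=\Ad(u^{-\check\rho})g(u^h)$ and $\sigma=\Ad(\zeta^{-\check\rho})$. This identifies $\frakG_1$ with the group of maps $\tilde g:\bbP^1\setminus\{u^h=1\}\to G$ such that $\tilde g(\zeta u)=\sigma\tilde g(u)$ and $\tilde g(\infty)=1$. Here we use that the stabilizer of the barycenter of an alcove is the Iwahori subgroup, $G$ being simply connected. The element $\varphi$ becomes $uY$. So $g$ is critical if and only if $\tilde g$ takes values in the maximal torus $T_Y$ that centralizes $Y$. Such a map is determined by its order $\mu\in X_*(T_Y)$ at $u=1$, namely
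\[\tilde g_\mu(u)=\prod_{k=0}^{h-1}(1-\zeta^k/u)^{\sigma^k\mu}.\]
Every $\mu$ occurs: the product is regular at $0$, since $\sum_k\sigma^k\mu=0$.

Identify $T_Y$ with $T$ by a conjugation that takes $Y$ to $\eta$. Then $g_\mu$ lies in the orbit of $z^\mu$. By the definition of $\varphi$, the value $\Psi(g)$ is the pairing of $-Y$ with the coefficient of $u^{-1}$ in $\tilde g$. As $\sigma Y=\zeta Y$, we get
\[\Psi(g_\mu)=\sum_k\zeta^k\langle Y,\sigma^k\mu\rangle=h\langle\eta,\mu\rangle .\]
Only finitely many $g_\mu$ lie in the support of $S_V$, and for these $\mu$ is in the convex hull of $W\la$. So the vanishing cycles of $S_V^\circ$ are perverse with finite support. They therefore lie in degree $0$, and there is no cancellation. For $\mu\in W\la$ they are non-zero at $g_\mu$, because $g_\mu$ is an isolated critical point on the smooth open orbit, where $S_V^\circ$ is a local system.
\end{proof}

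\begin{lem}\label{zero}
The exponents of $\Kl(V)$ at $0$ are the $\langle a,\mu\rangle$, where $\mu$ runs over the weights of $V$ with their multiplicities. In particular, $\Kl(V)$ has rank $\dim V$.
\end{lem}

\begin{proof}
Let the point $x$ of the Hecke stack run over $X\cup\{0\}$. The modifications of $\star$ then form Gaitsgory's family $\GR$ (\cite{Ga}), which is $X\times\Gr$ over $X$ and has fiber $G\pp t/I^-$ at $0$. It carries the $\bT$-torsor pulled back from $\Bun$. Over $X$ this torsor is $X\times\widetilde\Gr\times T$, and the kernel of the Hecke operator is $\calS=\calO_X\boxtimes S_V\boxtimes y^a$.

For $b\in\bbC/\bbZ$ let $\psi_b$ be the functor of nearby cycles at $x=0$ with exponent $b$, and put $Z_b=\psi_b\calS$. Nearby cycles commute with proper direct images, with smooth pull-backs, and with external products by a fixed module. Hence, as in \cite[\S4]{HNY},
\[\calA\otimes\psi_b\Kl(V)\simeq\calA*Z_b ,\]
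where the convolution now takes place at $0$.

The complex $Z_b$ is an iterated extension of shifts of standard objects $\Delta_w$, for $w$ in the affine Weyl group. Here $\Delta_w$ is the extension by zero of a rank one twisted module on the $I^-$-orbit of $w$. For any $w$, convolution with $\Delta_w$ takes $\chi$-twisted complexes to $\chi'$-twisted ones, for a suitable $\chi'=(\kappa,a')$. We claim that $\calA_\chi*\Delta_w\simeq\calA_{\chi'}$.

Using a reduced expression, we may assume that $w$ is a simple reflection. The modifications of $\star$ in position $w$ that are trivial as $\calG(0,1)$-torsors are then given by the non-identity elements of the corresponding simple root group of $I(1)$. On that group $\Psi$ is a coordinate. So the fiber of $\calA_\chi*\Delta_w$ at $\star$ is $R\Gamma_c(\bbG_m,y^{b'}\otimes e^y)$ for some $b'$, which is a line in degree $0$. This proves the claim. Writing $\on{Eu}$ for the Euler characteristic, we conclude that
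\begin{equation}\label{euler}
\dim\psi_b\Kl(V)=\sum_w(-1)^{\ell(w)}\on{Eu}\bigl((Z_b)_w\bigr).
\end{equation}

We compute the right side by localization. In the closure of the support of $\calS$, choose a $T$-stable affine neighborhood of $w$ on which the $\bT$-torsor is trivialized by $T$-eigensections. There $\calS$ becomes a constructible complex, equivariant against a rank one local system on $T$. Choose a circle in $T$ with the same fixed points as $T$, and a small invariant ball around $w$. The stalk of the nearby cycles is the cohomology of $\calS$ on the intersection of this ball with a nearby fiber.

Filter $\calS$ by its cohomology sheaves and by the orbit type strata of the circle. On a stratum without fixed points the quotient map $q$ is a principal circle bundle. The sheaf has semisimple monodromy along the fibers of $q$, so that $R^0q_*\simeq R^1q_*$. By the Gysin sequence, such a stratum contributes zero to the Euler characteristic of each generalized eigenspace of the monodromy around $x=0$. Thus $\on{Eu}((Z_b)_w)$ can be computed after restricting $\calS$ to the $T$-fixed points.

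Over $X$ the fixed points are the sections $x\mapsto(t-x)^\mu$, for $\mu\in\La$. Such a section extends to $x=0$, with value $t^\mu$. It lifts to the $\bT$-torsor over $X\cup\{0\}$, by means of a constant vector in $\calL_{z^\mu}$ and of the frame $(t-x)^\mu$. Over $X$, the $T$-coordinate of this lift is the value $(-x)^\mu$ of the frame at $t=0$. So $\calS$ restricts to $x^{\langle a,\mu\rangle}$ tensored with the stalk of $S_V$ above $z^\mu$.

By Theorem \ref{Satake}(2), it follows that $\on{Eu}((Z_b)_w)=\dim V(\mu)$ if $w=t^\mu$ and $b=\langle a,\mu\rangle$, and that it is zero otherwise. Since $\mu$ is in the coroot lattice, $\ell(t^\mu)$ is even. The lemma now follows from \eqref{euler}.
\end{proof}

It remains to understand the commutativity constraint. Fusion, corrected by the signs of Theorem \ref{Satake}(3), gives a natural horizontal automorphism $R_{V,V'}$ of $\Kl(V)\boxtimes\Kl(V')$ on $X^2$, such that
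\begin{equation}\label{R}
\Kl(\on{flip})=\on{flip}\circ R_{V,V'}\quad\text{on the diagonal}.
\end{equation}
Being horizontal on $X^2$, it lies in $\End\Kl(V)\otimes\End\Kl(V')$.

\begin{lem}\label{scalar}
If $V$ and $V'$ are irreducible, then $R_{V,V'}$ is a scalar.
\end{lem}

\begin{proof}
\emph{Step 1.} We construct an $H$-connection $\calE$ such that, for every $V$, each of $\Kl(V)$ and $\calE(V)$ is a direct summand of a multiple of the other. The construction adapts an idea of Drinfeld; compare \cite{LZ} and the appendix to \cite{JY}.

Let $\omega(V)$ be the fiber of $\Kl(V)$ at $1$. Let $\Gamma$ be the differential Galois group of $\Kl$ of a faithful representation. It acts on $\omega$ by monoidal automorphisms. Let $\calB=\bigoplus_\la V_\la^*\otimes\omega(V_\la)$ be the algebra of matrix coefficients. It is spanned by the entries of the universal matrices $\Phi_V\in\on{Hom}(\omega(V),V)\otimes\calB$. These are natural in $V$, and the product of $\calB$ is defined by $\Phi_{V\otimes V'}=\Phi_1\Phi_2$, where the indices $1,2$ refer to $V,V'$. Naturality for evaluation and coevaluation shows that $\Phi_V$ is invertible, with inverse the transpose of $\Phi_{V^*}$. Naturality for the flip and \eqref{R} give $\Phi_1\Phi_2=\Phi_2\Phi_1R$.

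For $\gamma\in\Gamma$ put $P_V(\gamma)=\Phi_V\gamma\Phi_V^{-1}\in\End(V)\otimes\calB$. Since $R$ commutes with $\gamma_1=\gamma\otimes1$, we have
\[P_1\Phi_2\Phi_1=\Phi_1\gamma_1\Phi_2R^{-1}=\Phi_1\Phi_2R^{-1}\gamma_1=\Phi_2\Phi_1\gamma_1=\Phi_2P_1\Phi_1 .\]
So $P_1$ commutes with $\Phi_2$, which means that the entries of $P_V(\gamma)$ are central. It also follows that $P_{V\otimes V'}=P_1P_2$.

Let $M$ be a simple $\calB$-module. As $\calB$ has countable dimension over $\bbC$, its center acts on $M$ by scalars. The $P_V(\gamma)$ thus become a tensor automorphism of the forgetful functor, and we obtain a homomorphism $\Gamma\to H$. The matrix $\Phi_V$ gives a $\Gamma$-isomorphism $\omega(V)\otimes M\simeq V\otimes M$, where $\Gamma$ acts trivially on $M$. So each of $\omega(V)$ and $V$ is a summand of a finite multiple of the other. In particular, $\Gamma\to H$ is algebraic, and it defines the required $\calE$.

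\emph{Step 2: generic $a$.} By Lemma \ref{infty}, $\calE$ is regular singular at $0$ and has slope $1/h$ at $\infty$. By Lemma \ref{rigid} it is some $\nabla_{a',c'}$. The connections $\calE(V)$ and $\Kl(V)$ have the same sets of exponents. By Lemma \ref{zero}, the groups $\langle a',\La_N\rangle$ and $\langle a,\La_N\rangle$ therefore have the same image in $\bbC/\bbQ$. If $a$ is generic, this image has rank $\ell$, so $a'$ is generic too.

For irreducible $V$, Lemma \ref{schur} then gives $\End\calE(V)=\bbC$. By the Krull--Schmidt theorem $\Kl(V)$ is a multiple of $\calE(V)$, and the two have the same rank. So $\End\Kl(V)=\bbC$, and $R_{V,V'}$ is a scalar.

\emph{Step 3: arbitrary $a$.} It suffices to consider the fiber of $R_{V,V'}$ at one point $(x,x')$ with $x\ne x'$. Define $\frakG_{x,x'}$ in the same way as $\frakG_x$, allowing poles at both points. Multiplication in the two orders gives two open embeddings
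\[m_1,m_2:\frakG_x\times\frakG_{x'}\to\frakG_{x,x'} .\]
They respect $\Psi$ and $\tau$, and they identify the Satake sheaves in a way that does not involve $a$. Both induce isomorphisms on the cohomology groups analogous to \eqref{integral}. Indeed, outside their images the intermediate bundle is not in $\bbA^1$, and there $\calA*S_V$ and $\calA*S_{V'}$ vanish. Up to a fixed sign, the fiber of $R_{V,V'}$ is $m_{2!}^{-1}m_{1!}$.

These groups have a topological description. For a regular complex $K$ on $\bbA^1$, the complex $R\Gamma_c(\bbA^1,K\otimes e^s)$ is functorially isomorphic to $R\Gamma_c(\Pi,K)$, where $\Pi$ is a suitable closed half plane with the singularities of $K$ in its interior (\cite{Ma}). Our stratifications do not depend on $a$, so one $\Pi$ serves for all $a$.

In this description we can replace $y^a$ by the universal rank one local system on $T$, with coefficients in $\bbC[\La]$. The compactly supported cohomology of $\Psi^{-1}(\Pi)$ becomes a perfect complex on the torus $\on{Spec}\bbC[\La]$. All its fibers lie in degree $0$, so it is a vector bundle. The maps $m_{1!}$ and $m_{2!}$ become isomorphisms of vector bundles. So $m_{2!}^{-1}m_{1!}$ is a scalar on a Zariski closed subset of the torus. By Step 2 this subset contains the images of all generic $a$, and these are dense.
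\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r(\la,\mu)$ be the scalar $R_{V_\la,V_\mu}$. By \eqref{R} and the hexagon axiom, $r(\nu,\mu)=r(\la,\mu)r(\la',\mu)$ whenever $V_\nu\subset V_\la\otimes V_{\la'}$, and similarly in the second variable. So $r$ is a bicharacter of $X^*(Z(H))$. Apply $\Kl$ to the composite
\[\bbC\to V_\la\otimes V_\la^*\to V_\la^*\otimes V_\la\to\bbC .\]
This gives $\dim V_\la=r(\la,\la)^{-1}\on{rk}\Kl(V_\la)$. By Lemma \ref{zero}, $r$ is alternating.

If $Z(H)$ is cyclic, it follows that $r=1$. Otherwise $X^*(Z(H))\simeq(\bbZ/2)^2$, and $r(\la,\mu)=\varepsilon(\la,\mu)/\varepsilon(\mu,\la)$ for a $\pm1$-valued bicharacter $\varepsilon$. Multiplying the tensor structure by $\varepsilon$ then makes $r=1$. In either case $R$ is the identity on $X^2$. Hence $\Kl$ is symmetric, so that it is an $H$-connection, and $\calA$ is a Hecke eigensheaf with this eigenvalue.

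By Lemmas \ref{infty} and \ref{rigid}(2), we have $\Kl\simeq\nabla_{a',c'}$ for some $a'$ and $c'$. By Lemma \ref{zero}, the elements $\exp(2\pi ia')$ and $\exp(2\pi ia)$ have the same trace in every representation of $H$. So they are $W$-conjugate, and by Lemma \ref{rigid}(1) we may take $a'=a$.

Finally, compare the exponential factors of \eqref{uform} with those of Lemma \ref{infty}. For every $v\in\bbC$ and every dominant $\la\in\La_N$ we get
\[\max_{w\in W}\on{Re}\langle v\eta_{c'},w\la\rangle=\max_{w\in W}\on{Re}\langle v\eta,w\la\rangle .\]
Thus $\on{Re}(v\eta_{c'})$ and $\on{Re}(v\eta)$ have the same dominant $W$-conjugate. As $W$ is finite, a single $w$ takes the second to the first for two values of $v$ that are linearly independent over $\mathbb R$. Then $\eta_{c'}=w\eta$, and so $c'=c(\Psi)$.
\end{proof}

\begin{rmk}
The eigenvalue depends on $\kappa$ only through $N$. If $N$ is prime to the lacing number of $G$, then $n_i=N$ for all $i$, and the theorem gives a Shimura correspondence
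\[\Kl_{\kappa,a,\Psi}(V_{N\la})\simeq\Kl_{0,Na,N\Psi}(V_\la)\qquad(\la\in\La\text{ dominant}).\]
The two sides are integrals over varieties whose dimensions differ by a factor of $N$.
\end{rmk}

\begin{rmk}
The smallest new case can be checked by hand. Let $G=\on{SL}_2$ and $\kappa=1/2$, so that $H=\on{SL}_2$. Let $\Psi$ be the sum of the two standard root coordinates, and write $a$ for $\langle a,\alpha^\vee\rangle$. For the standard representation of $H$, the periods of \eqref{integral} have the form
\[\iint\exp\Bigl(s-\frac{x(1-y)^2}{sy}\Bigr)s^{1/2}y^a\,\frac{ds}{s}\frac{dy}{y}.\]
The integral in $s$ is elementary, and leaves $\int\exp\bigl(2\sqrt{-x}\,(y^{1/2}-y^{-1/2})\bigr)y^a\,dy/y$. This is killed by $(x\partial_x)^2-a^2-4x$, in agreement with $c(\Psi)=4$.
\end{rmk}

\begin{rmk}
We have not treated non-split groups, or the other parahoric subgroups of \cite{Yun}. For the latter, the exponents at $0$ and the formal type at $\infty$ no longer determine the connection. One would also need to know the unipotent part of the monodromy.
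\end{rmk}

\end{document}
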